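# Reed–Muller codes achieve the smoothing capacity of every Rényi order and the strong secrecy capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add Bernoulli noise to a uniformly random Reed–Muller codeword. For every order $\alpha\in(0,\infty]$, we prove that the Rényi divergence of the result from uniform tends to zero at all rates above the smoothing capacity, and we find its exact asymptotics. The case $\alpha=1$ shows that nested Reed–Muller codes achieve the secrecy capacity of the binary symmetric wiretap channel under strong secrecy. The case $\alpha=1/2$ shows that Reed–Muller codes achieve the Holevo capacity of the binary pure-state channel with vanishing block error. One ingredient is a new inequality, valid for every binary linear code, that reduces all orders $\alpha>1$ to $\alpha=1$.

## 1. Introduction

Fix $\delta\in(0,1/2)$ and put $\rho=1-2\delta$. Write $Z^\rho$ for a vector of independent Bernoulli$(\delta)$ bits. For a linear code $C\subseteq\mathbb F_2^n$, let $X$ be uniform on $C$ and independent of $Z^\rho$, and define
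$$\Delta_\alpha(C,\rho)=D_\alpha(X+Z^\rho\,\|\,U_n),$$
where $U_n$ is the uniform distribution. Rates, capacities and the binary entropy functions $h,h_\alpha$ are in bits. All other entropies and divergences are in nats.

### 1.1 Previous results

The *smoothing capacity* $S_\alpha$ is the infimum of the rates at which some sequence of codes makes this divergence tend to zero. Yu and Tan [2] and Pathegama and Barg [1] proved that
$$S_\alpha=\begin{cases}1-h(\delta),&0<\alpha\le1,\\ 1-h_\alpha(\delta),&1<\alpha\le\infty.\end{cases}$$
The proofs use random codes. See [3] for general channels and [4, 5] for random linear codes. Polar codes attain $S_1$ [13]. For Reed–Muller (RM) codes, the best results I know of are the following.

* Using inequalities of Samorodnitsky [6], Pathegama and Barg [1] showed that RM codes attain $S_\alpha$ for $\alpha\in\{2,3,\dots,\infty\}$. Abawonse, Hązła and O'Donnell [7] proved the required inequality for all real $\alpha\ge2$, so the same argument covers those orders.
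* For $\alpha=1$, the method of [1] needs $R>(1-2\delta)^2$, which exceeds $S_1$. On the binary symmetric wiretap channel with crossover probabilities $\delta_b<\delta_e$, it gives strong secrecy at rates below $4\delta_e(1-\delta_e)-h(\delta_b)$. The secrecy capacity is $h(\delta_e)-h(\delta_b)$.
* For the dual problem of decoding on classical–quantum channels, Mandal and Pfister [8] obtained bit error probability $e^{-\Omega(\sqrt{\log n})}$ below the Holevo capacity. They state vanishing block error, and strong secrecy of RM codes up to capacity, as open problems, and cite [1] as the best known bound.

### 1.2 New results

The code $\mathrm{RM}(r,m)$ has length $n=2^m$. It consists of the functions $\mathbb F_2^m\to\mathbb F_2$ of degree at most $r$. Its dual is $\mathrm{RM}(m-r-1,m)$, which has minimum distance $d=2^{r+1}$. Let $A_d$ be the number of dual words of weight $d$. This is the number of $(r+1)$-dimensional affine subspaces of $\mathbb F_2^m$ [19]. If the rate tends to a limit in $(0,1)$, then $r=m/2+O(\sqrt m)$ and $d=n^{1/2+o(1)}$.

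**Theorem 1.** Fix $\delta\in(0,1/2)$ and $\alpha\in(0,\infty]$. Let $C=\mathrm{RM}(r,m)$, where $m\to\infty$ and the rate tends to $R\in(S_\alpha,1)$. Then
$$\Delta_\alpha(C,\rho)=(1+o(1))\cdot\begin{cases}\frac\alpha2\,A_d\,\rho^{2d},&\alpha<\infty,\\[2pt] A_d\,\rho^{d},&\alpha=\infty.\end{cases}$$
In particular $\Delta_\alpha=\exp(-n^{1/2+o(1)})$, and RM codes attain $S_\alpha$ for every $\alpha\in(0,\infty]$.

Attainment throughout $0<\alpha<2$, which includes the KL divergence, is new, as is the asymptotic formula.

**Theorem 2.** Let $\alpha\in(1,\infty]$. Define $\delta'\in(0,1/2)$ by $h(\delta')=h_\alpha(\delta)$, and put $\tau=1-2\delta'$. Every binary linear code $C$ satisfies
$$\Delta_\alpha(C,\rho)\le\Delta_1(C,\tau).$$
Equivalently, $H_\alpha(AZ^\rho)\ge H(AZ^\tau)$ for every matrix $A$ over $\mathbb F_2$.

Equality holds for $C=\{0\}$, so $\tau$ cannot be decreased. Theorem 2 shows that any sequence of linear codes attaining $S_1$ at noise level $\delta'$ attains $S_\alpha$ at noise level $\delta$.

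**Corollary 3 (strong secrecy).** Let $W_b,W_e$ be binary-input memoryless symmetric (BMS) channels with capacities $I_b>I_e>0$. Let $C_e\subset C_b$ be RM codes whose rates tend to $R_e,R_b$, where $I_e<R_e<R_b<I_b$. Identify messages with the cosets of $C_e$ in $C_b$, and transmit a uniform element of the chosen coset. Then the block error probability over $W_b$ tends to zero. For every message distribution, the mutual information between the message and the output of $W_e$ is at most $\exp(-n^{1/2+o(1)})$.

If $W_e$ is degraded with respect to $W_b$, then $I_b-I_e$ is the secrecy capacity [21]. In the example $(\delta_b,\delta_e)=(0.05,0.3)$ of [1], the achievable rate rises from $0.5536$ to the capacity $0.5949$.

**Corollary 4 (pure-state channel).** Consider the channel $x\mapsto|\psi_x\rangle$, $x\in\mathbb F_2$, with $\langle\psi_0|\psi_1\rangle=\rho$. Its Holevo capacity is $h(\delta)$. Take RM codes whose rates tend to a limit in $(0,h(\delta))$, with minimum distance $d$ and $A_d$ words of weight $d$. The square-root measurement has block error probability $(1+o(1))\frac14A_d\rho^{2d}$.

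No claim is made about efficient decoding.

### 1.3 Method

Section 3 proves Theorem 2. Section 4 shows that above capacity each code bit is almost independent of the other channel outputs. This gives $\Delta_1\le n\,e^{-\Omega(\sqrt m\ln m)}$, and Theorem 2 turns that bound into an $L^q$ bound for some $q>1$. In Sections 5 and 6, a little extra noise removes all high frequencies in $L^q$, and the low frequencies are counted directly.

Section 4 adapts the use of symmetry and nesting developed by Reeves and Pfister [9, 12] and Abbe and Sandon [10, 11] for rates below capacity. Averaging over subspaces, and treating low degrees by hypercontractivity, come from those works. Lemma 8 is a classical, degree-sensitive counterpart of the quantum recursion in [8]. Lemma 9 supplies the low-degree estimate needed above capacity.

## 2. Preliminaries

Let $\chi_u(y)=(-1)^{u\cdot y}$, and define the noise operator by $T_z\chi_u=z^{|u|}\chi_u$. The density of $X+Z^\rho$ with respect to $U_n$ is
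$$f_\rho=\sum_{u\in C^\perp}\rho^{|u|}\chi_u. \tag{1}$$
With expectations under $U_n$, we have $\Delta_\alpha=\frac1{\alpha-1}\ln \mathbb E f_\rho^\alpha$, $\Delta_1=\mathbb E f_\rho\ln f_\rho$ and $\Delta_\infty=\ln\max f_\rho$.

If $C=\ker A$, then $X+Z^\rho$ is uniform on a coset of $C$ given $AZ^\rho$. Hence
$$\Delta_\alpha(C,\rho)=\operatorname{rank}(A)\ln2-H_\alpha(AZ^\rho),$$
so the two forms of Theorem 2 are equivalent.

Put
$$\mu_a(x)=\frac{(1+x)^a+(1-x)^a}{2},\qquad c_\alpha(x)=\frac{\ln\mu_\alpha(x)}{\alpha-1},$$
and define $c=c_1$ and $c_\infty$ as limits. Then $c_\alpha(\rho)=(1-h_\alpha(\delta))\ln 2$, so the condition in Theorem 2 reads $c(\tau)=c_\alpha(\rho)$. The function $c$ is even, and
$$c(0)=0,\qquad c''(x)=\frac1{1-x^2},\qquad c(x)\le x^2,\qquad c(x)=\sup_{L\in\mathbb R}\,(Lx-\ln\cosh L).$$

Every BMS channel $W$ is equivalent to one with output $(t,x+Z^t)$, where $t\in[0,1]$ is random and independent of the input $x$. Its capacity is $\mathbb E c(t)/\ln 2$. Let $Q$ be its output law for a uniform input bit. Let $\Delta(C,W)$ be the KL divergence from $Q^{\otimes n}$ of the output law for a uniform codeword.

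The next lemma is the known fact that the binary symmetric channel is the least capable BMS channel of a given capacity [16].

**Lemma 5.** If $\mathbb E c(t)=c(\tau)$, then $\Delta(C,W)\le\Delta_1(C,\tau)$.

*Proof.* The quantity $\Delta(C,W)$ is the average over $t_1,\dots,t_n$ of $D(Y\|U_n)$, where $Y_i=X_i+Z^{t_i}_i$. Fix all $t_j$ with $j\ne i$. By the chain rule,
$$D(Y\|U_n)=D(Y_{\sim i}\|U_{n-1})+\mathbb E\,c(t_iF_i),\qquad F_i=\mathbb E[(-1)^{X_i}\mid Y_{\sim i}].$$
Mrs. Gerber's lemma [15] says that, for fixed $x$, $c(tx)$ is a concave function of $c(t)$. By Jensen's inequality, replacing $t_i$ with $\tau$ cannot decrease the average. Do this for each $i$. ∎

## 3. Proof of Theorem 2

Let $\beta$ be the Bernoulli$(\delta)$ law, and let $c(\tau)=c_\alpha(\rho)$.

### 3.1 An inequality for two bits

**Lemma 6.** Let $1<\alpha\le2$ and $k=\alpha/(\alpha-1)$. Let $V,N$ be bits with any joint distribution, and let the single noise bit $Z^\tau$ be independent of $V$. Then
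$$H(V+Z^\tau)\le H(V+N)+k\,\mathbb E D(P_{N|V}\|\beta).$$

*Proof.* Put $v=(-1)^V$, $y=(-1)^{V+N}$, $x=\mathbb Ev$ and $\mathcal D=\mathbb E D(P_{N|V}\|\beta)$. Replacing $V$ with $V+1$ if necessary, assume $x\in[0,1]$. We must prove
$$c(\mathbb Ey)-k\mathcal D\le c(\tau x).$$

*Step 1: a Legendre transform.* Apply the Gibbs variational inequality conditionally on $V$. For real $\ell$ it gives
$$\ell\,\mathbb Ey-\mathcal D\le\mathbb E\ln(\cosh\ell+\rho v\sinh\ell).$$
Use $c(\mathbb Ey)=\sup_\ell(k\ell\,\mathbb Ey-\ln\cosh k\ell)$ and put $\theta=\tanh\ell$. Since $\cosh k\ell/\cosh^k\ell=\mu_k(\theta)$,
$$c(\mathbb Ey)-k\mathcal D\le G(x):=\sup_{|\theta|<1}\big\{k\,\mathbb E\ln(1+\rho\theta v)-\ln\mu_k(\theta)\big\}.$$
Substitute $\rho\theta=\tanh(g/k)$, so that $1+\rho\theta v=e^{vg/k}/\cosh(g/k)$. Then
$$G(x)=\sup_{|g|<k\operatorname{artanh}\rho}\{xg-\psi(g)\},\qquad \psi=\ln\frac{u_+^k+u_-^k}{2},$$
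where
$$u_\pm=\cosh(g/k)\pm\rho^{-1}\sinh(g/k)=(1\pm\theta)\cosh(g/k)>0.$$
The function $\psi$ is even, and $\psi(0)=\psi'(0)=0$.

*Step 2: the endpoint.* Hölder's inequality on two points gives $1+\rho\theta\le\mu_\alpha(\rho)^{1/\alpha}\mu_k(\theta)^{1/k}$, with equality when $\frac{1+\theta}{1-\theta}=\big(\frac{1+\rho}{1-\rho}\big)^{\alpha-1}$. Therefore
$$G(1)=c_\alpha(\rho)=c(\tau).$$
This supremum is attained at an interior point $g_1>0$, so $\psi'(g_1)=1$.

*Step 3: a differential equation.* We have $k^2u_\pm''=u_\pm$ and $k^2(u_\pm')^2=u_\pm^2+\rho^{-2}-1$. Hence
$$(u_\pm^k)''=u_\pm^k+\tfrac{k-1}{k}(\rho^{-2}-1)\,u_\pm^{k-2},$$
and so
$$\psi''+(\psi')^2=K(g):=1+\frac{k-1}{k}(\rho^{-2}-1)\,\frac{u_+^{k-2}+u_-^{k-2}}{u_+^{k}+u_-^{k}}>1. \tag{2}$$
Moreover,
$$\frac{u_+^{k}+u_-^{k}}{u_+^{k-2}+u_-^{k-2}}=\cosh^2(g/k)\,\Big[1+\theta^2+2\theta\tanh\big((k-2)\operatorname{artanh}\theta\big)\Big].$$
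Since $k\ge2$, this expression increases for $g\ge0$. Thus $K$ decreases for $g\ge0$.

*Step 4: comparison.* By (2), $\psi''>0$ wherever $|\psi'|\le1$. So $\psi'$ meets each level $x\in[0,1]$ at most once, and crosses it upwards. By Step 2 it does meet this level, at a point $g(x)\in[0,g_1]$. This point is the maximizer defining $G(x)$. The function $g(x)$ is smooth and increasing, and
$$G'(x)=g(x),\qquad G''(x)=\frac1{K(g(x))-x^2}.$$
Let $E(x)=G(x)-c(\tau x)$. Then $E(0)=E'(0)=E(1)=0$, and
$$E''(x)=\frac1{K(g(x))-x^2}-\frac1{\tau^{-2}-x^2}.$$
Both denominators are positive, so $E''$ has the sign of the increasing function $\tau^{-2}-K(g(x))$. Hence, for some $x_0\in[0,1]$, $E$ is concave on $[0,x_0]$ and convex on $[x_0,1]$. On the first interval, $E(0)=E'(0)=0$ gives $E\le0$. On the second, $E(x_0)\le0$ and $E(1)=0$ give $E\le0$. ∎

### 3.2 The case $1<\alpha\le2$

Let $a_1,\dots,a_n$ be the columns of $A$, and let $P$ be the law of $AZ^\rho$. Put $\Omega=\sum_sP(s)^\alpha$ and $k=\alpha/(\alpha-1)$. Let $N=(N_1,\dots,N_n)$ have the law
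$$\nu(z)=\beta^{\otimes n}(z)\,P(Az)^{\alpha-1}/\Omega.$$
Then $AN$ has law $P^\alpha/\Omega$, so
$$H(AN)=-\alpha\,\mathbb E\ln P(AN)+\ln\Omega,\qquad D(\nu\|\beta^{\otimes n})=(\alpha-1)\,\mathbb E\ln P(AN)-\ln\Omega .$$
Put $D_i=\mathbb ED(P_{N_i|N_{<i}}\|\beta)$. The chain rule gives $\sum_iD_i=D(\nu\|\beta^{\otimes n})$, and therefore
$$H(AN)+k\sum_iD_i=(1-k)\ln\Omega=H_\alpha(AZ^\rho). \tag{3}$$

Take $Z=Z^\tau$ independent of $N$, and define
$$\Sigma_i=\sum_{j\le i}a_jN_j+\sum_{j>i}a_jZ_j.$$
We claim that
$$H(\Sigma_{i-1})\le H(\Sigma_i)+kD_i. \tag{4}$$
This is clear if $a_i=0$. Otherwise, choose a basis whose first vector is $a_i$, and write
$$\sum_{j<i}a_jN_j+\sum_{j>i}a_jZ_j=(V,B),$$
where $V$ is the first coordinate. Then $\Sigma_{i-1}=(V+Z_i,B)$ and $\Sigma_i=(V+N_i,B)$. Also, $Z_i$ is independent of $(V,B)$. Lemma 6, applied conditionally on $B$, gives
$$H(\Sigma_{i-1})\le H(\Sigma_i)+k\,\mathbb ED(P_{N_i|V,B}\|\beta).$$
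The pair $(V,B)$ is a function of $(N_{<i},Z)$, and $Z$ is independent of $N$. By convexity of divergence, the last expectation is at most $D_i$. This proves (4).

Summing (4) over $i$ and using (3) gives $H(AZ^\tau)\le H_\alpha(AZ^\rho)$.

### 3.3 The case $2\le\alpha\le\infty$

This range follows from known results. By [7, Theorem 1], every nonnegative function $f$ on $\mathbb F_2^n$ satisfies
$$\ln\|T_\rho f\|_\alpha\le\mathbb E_S\ln\|\mathbb E(f\mid S)\|_\alpha .$$
Here $S$ contains each coordinate independently with probability $\lambda=c_\alpha(\rho)/\ln2$, and $\mathbb E(f\mid S)$ averages over the coordinates outside $S$.

Taking $f$ to be the density of $X$ gives $\Delta_\alpha(C,\rho)\le\mathbb E_SD_\alpha(X_S\|U_{|S|})$. Since $X_S$ is uniform on a subspace, this last divergence does not depend on its order. The right side therefore equals $\Delta(C,W)$, where $W$ is the erasure channel of capacity $\lambda$. Lemma 5 finishes the proof. ∎

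## 4. A single code bit above capacity

Let $X$ be uniform on $\mathrm{RM}(r,m)$ and put $\xi=(-1)^{X(0)}$. A subscript $*$ denotes restriction to the nonzero points of $\mathbb F_2^m$. Let $Z=Z^\rho$ be noise on those points, and define
$$Y=X_*+Z,\qquad F(y)=\mathbb E[\xi\mid Y=y],\qquad M=M(r,m,\rho)=\mathbb EF(Y)^2.$$
Extra noise cannot increase $M$, so $M$ is nondecreasing in $\rho$.

For every codeword $x$, linearity gives $F(y+x_*)=(-1)^{x(0)}F(y)$. Consequently
$$F(Z)=\xi F(Y),\qquad \mathbb EF(Z)=\mathbb EF(Z)^2=M. \tag{5}$$
Expand $F$ in the orthonormal basis for the law of $Z$:
$$F=\sum_S\widehat F(S)\,\phi^\rho_S,\qquad \phi_S^\rho(z)=\prod_{i\in S}\frac{(-1)^{z_i}-\rho}{\sqrt{1-\rho^2}}.$$
By (5), $\sum_S\widehat F(S)^2=M$.

**Lemma 7.** If the rate is at least $c(\rho)/\ln2+\gamma$ with $\gamma>0$, then $1-M\ge\gamma^2$.

*Proof.* Given all $n$ noisy coordinates, $X$ has conditional entropy at least $n\gamma\ln 2$. By subadditivity and translation invariance of the code, this entropy is at most $nH(X(0)\mid Y)$. The standard bound $h(p)\le2\sqrt{p(1-p)}$ now gives
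$$\gamma\le\mathbb E\sqrt{1-F(Y)^2}\le\sqrt{1-M}.\qquad∎$$

**Lemma 8.** Let $j\ge1$ and $M^+=M(r+j,m+j,\rho)$. Then $M^+\le M$, and
$$(1-M)^2M^+\le\sum_{S\ne\emptyset}(|S|+1)^{-j}\,\widehat F(S)^2 .$$

*Proof.* In this proof $X,\xi,Y,Z$ refer to the longer code, while $F$ and $M$ refer to the shorter one.

Let $L:\mathbb F_2^m\to\mathbb F_2^{m+j}$ be an injective linear map, and put $F_L(z)=F(z\circ L)$. Place the words of $\mathrm{RM}(r,m)$ on the image of $L$ and extend them by zero. The indicator of the image has degree $j$, so this gives a subcode of $\mathrm{RM}(r+j,m+j)$.

Write $X=X'+X''$, where $X'$ is uniform on this subcode and $X''$ is an independent uniform word of the longer code. Write $\xi=\xi'\xi''$ accordingly, and put $Y'=X'_*+Z$. Outside the image of $L$, the vector $Y'$ is independent noise. Using (5) for the shorter code, we get
$$\mathbb E[\xi\mid Y',X'']=\xi''F_L(Y')=\xi F_L(Z).$$
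Since $Y=Y'+X''_*$, it follows that
$$\mathbb E[\xi\mid Y]=\mathbb E[\xi F_L(Z)\mid Y]. \tag{6}$$
Jensen's inequality gives $M^+\le M$.

Now choose $L$ uniformly at random and put $\bar F=\mathbb E_LF_L$. Then $\bar F(Z)$ has mean $M$. Averaging (6) over $L$ and subtracting $M\,\mathbb E[\xi\mid Y]$ gives
$$(1-M)\,\mathbb E[\xi\mid Y]=\mathbb E[\xi(\bar F(Z)-M)\mid Y].$$
Hence $(1-M)^2M^+\le\operatorname{Var}\bar F(Z)$.

Let $S$ be a set of nonzero points of $\mathbb F_2^{m+j}$ whose span has dimension $s$. Then $2^s\ge|S|+1$. If $s>m$, the image of $L$ cannot contain $S$. Otherwise,
$$\Pr[S\subseteq\operatorname{im}L]=\prod_{i=0}^{s-1}\frac{2^m-2^i}{2^{m+j}-2^i}\le2^{-js}\le(|S|+1)^{-j}.$$
The coefficient $\widehat{F_L}(S)$ vanishes unless $S\subseteq\operatorname{im}L$. By Cauchy–Schwarz,
$$\big(\mathbb E_L\widehat{F_L}(S)\big)^2\le(|S|+1)^{-j}\,\mathbb E_L\widehat{F_L}(S)^2 .$$
Sum over $S\neq\emptyset$ and use $\widehat{F_L}(LS')=\widehat F(S')$. ∎

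**Lemma 9.** Let $\varepsilon>0$ and $\rho'=\rho+\varepsilon<1$, and put $M'=M(r,m,\rho')$. For every integer $k\ge0$,
$$\sum_{|S|\le k}\widehat F(S)^2\le(2/\varepsilon^2)^{2k}\,(M')^{4/3}.$$

*Proof.* Let $\eta=\rho/\rho'$. Write $Z=Z'+Z''$ with independent $Z'=Z^{\rho'}$ and $Z''=Z^\eta$. Put $Y'=X_*+Z'$ and $F'(Y')=\mathbb E[\xi\mid Y']$.

The correlation coefficient of $(-1)^{Z_i}$ and $(-1)^{Z''_i}$ is
$$\kappa=\frac{\rho'-\rho\eta}{\sqrt{(1-\rho^2)(1-\eta^2)}}=\sqrt{\frac{\rho'^2-\rho^2}{1-\rho^2}}\ge\varepsilon .$$
Each $Z_i$ takes two values and the coordinates are independent, so $\mathbb E[\phi^\eta_S(Z'')\mid Z]=\kappa^{|S|}\phi_S^\rho(Z)$. Define
$$\Lambda=\sum_{|S|\le k}\widehat F(S)^2,\qquad p=\sum_{|S|\le k}\kappa^{-|S|}\widehat F(S)\,\phi_S^\eta(Z'').$$
Then $\Lambda=\mathbb E[F(Z)p]$ and $\|p\|_2\le\varepsilon^{-k}\sqrt\Lambda$.

Both $Y=Y'+Z''$ and $p$ are functions of $(Y',Z'')$, and $\mathbb E[\xi\mid Y',Z'']=F'(Y')$. Using (5), Hölder's inequality and $|F|,|F'|\le1$, we obtain
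$$\Lambda=\mathbb E[\xi F(Y)p]=\mathbb E[F'(Y')F(Y)p]\le(M'M)^{1/3}\|p\|_3\le(M')^{2/3}\|p\|_3 .$$

Hypercontractivity [17, Theorem 10.21] gives $\|p\|_3\le(\sqrt2\,\lambda^{-1/6})^k\|p\|_2$ for a polynomial of degree at most $k$ in independent bits, each of whose values has probability at least $\lambda$. Here $\lambda=(1-\eta)/2\ge\varepsilon/2$, so $\sqrt2\,\lambda^{-1/6}\le2/\varepsilon$. Thus $\Lambda\le(M')^{2/3}(2/\varepsilon^2)^k\sqrt\Lambda$, which is the claim. ∎

**Proposition 10.** Fix $\tau\in(0,1)$. Suppose the rate of $C=\mathrm{RM}(r,m)$ tends to $R\in(c(\tau)/\ln2,\,1)$. There is a constant $a>0$ such that, for large $m$,
$$\Delta_1(C,\tau)\le n\,M(r,m,\tau)\le n\,e^{-a\sqrt m\,\ln m}.$$

*Proof.* Let $\widetilde Y=X+Z^\tau$ on all $n$ coordinates. By the chain rule and translation invariance,
$$\Delta_1(C,\tau)\le\sum_i\big(\ln2-H(\widetilde Y_i\mid\widetilde Y_{\sim i})\big)=n\,\mathbb Ec(\tau F(Y))\le nM(r,m,\tau).$$

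For the second inequality, choose $\tau^*\in(\tau,1)$ and $\gamma>0$ with $c(\tau^*)/\ln2+3\gamma\le R$. Put $J=\lfloor\gamma\sqrt m/2\rfloor$, and define
$$M_i(\sigma)=M(r-2J+i,\;m-2J+i,\;\sigma),\qquad 0\le i\le2J .$$
The rates of $\mathrm{RM}(r',m')$ and $\mathrm{RM}(r'-1,m'-1)$ differ by $2^{-m'}\binom{m'-1}{r'}\le1/(2\sqrt{m'-1})$. So for large $m$, all the codes involved have rate at least $R-2\gamma$. Lemma 7 gives $1-M_i(\sigma)\ge\gamma^2$ for all $\sigma\le\tau^*$. Lemma 8 with $j=J$ then gives, for large $m$,
$$M_J(\tau^*)\le\gamma^{-4}2^{-J}\le e^{-J/2}. \tag{7}$$

We improve this bound repeatedly. Suppose that $\tau\le\sigma\le\tau^*-1/m$ and $M_i(\sigma+1/m)\le e^{-b}$, where $b\ge J/2$. Put $j=\lceil b/\ln m\rceil$, and assume $i+j\le2J$.

Split the sum in Lemma 8 at $k=\lfloor m^{1/3}\rfloor$. For $|S|\le k$, use Lemma 9 with $\varepsilon=1/m$. For $|S|>k$, use $(|S|+1)^{-j}\le e^{-b/3}$ and $\sum_S\widehat F(S)^2=M_i(\sigma)\le e^{-b}$. This gives
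$$M_{i+j}(\sigma)\le\gamma^{-4}\big((2m^2)^{2k}+1\big)e^{-4b/3}\le e^{-5b/4}. \tag{8}$$
The last inequality holds for large $m$, uniformly in $b\ge J/2$, because the prefactor is $e^{o(\sqrt m)}$.

Let $b_s=(5/4)^sJ/2$, and let $s_0$ be the first index with $b_{s_0}\ge(J\ln m)/10$. For large $m$ we have $s_0=O(\ln\ln m)$ and $b_{s_0}\le(J\ln m)/8$. Starting from (7), apply (8) a total of $s_0$ times. These applications are permitted for two reasons. The noise parameter falls by $s_0/m<\tau^*-\tau$. The index $i$, which starts at $J$, rises by
$$\sum_{s<s_0}\Big\lceil\frac{b_s}{\ln m}\Big\rceil\le\frac{4b_{s_0}}{\ln m}+s_0\le J .$$
By monotonicity in $i$ and $\sigma$, we conclude that $M(r,m,\tau)=M_{2J}(\tau)\le e^{-(J\ln m)/10}$. ∎

## 5. Low and high frequencies

Let $C=\mathrm{RM}(r,m)$ have rate tending to a limit in $(0,1)$. Put
$$\ell=\lceil\sqrt m\,(\ln m)^{3/4}\rceil,\qquad w=n2^{-\ell}.$$
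For every fixed $a>0$,
$$d=o(w),\qquad n\,e^{-a\sqrt m\ln m}=o(w). \tag{9}$$

**Lemma 11.** We have $A_d=e^{o(d)}$. For every fixed $\sigma\in(0,1)$,
$$\sum_{u\in C^\perp,\ 0<|u|\le w}\sigma^{|u|}=(1+o(1))A_d\,\sigma^d .$$

*Proof.* Let $\mathcal N(t)$ count the dual words of weight at most $t$. We first show that $\ln\mathcal N(t)=o(t)$ uniformly for $d\le t\le w$, using the derivative method of Kaufman, Lovett and Porat [18].

Put $r'=m-r-1$. Choose the integer $k$ with $n/8<2^kt\le n/4$. Then $\ell-2\le k\le r'$. For a dual word $u$ with $|u|\le t$ and a $k$-dimensional subspace $B\subseteq\mathbb F_2^m$, define
$$u_B(x)=\sum_{b\in B}u(x+b)\in\mathbb F_2 .$$
This is a $k$-fold derivative of $u$, so it has degree at most $r'-k$. It is also invariant under translation by $B$. Hence, as $u$ and $B$ vary, there are at most $2^{m^2+\binom{m-k}{\le r'-k}}$ such functions.

Fix $u$ and $x$, and choose $B$ uniformly. Each nonzero vector lies in $B$ with probability at most $2^{k-m}$. Therefore
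$$\Pr[u_B(x)\ne u(x)]\le t2^{k-m}\le1/4.$$
By Hoeffding's inequality, the majority of $8m+1$ independent copies of $u_B(x)$ differs from $u(x)$ with probability less than $2^{-m}$. A union bound over $x$ shows that $u$ is the pointwise majority of some $8m+1$ of these functions. Thus
$$\log_2\mathcal N(t)\le(8m+1)\Big(m^2+\binom{m-k}{\le r'-k}\Big).$$
Since $|m-2r'|=O(\sqrt m)$, we have $m+k-2r'\ge k/2$ for large $m$. Hoeffding's inequality gives
$$\binom{m-k}{\le r'-k}\le2^{m-k}e^{-k^2/(8m)}\le8t\,e^{-(\ln m)^{3/2}/9}.$$
Together with $m^3=o(d)$, this proves $\ln\mathcal N(t)=o(t)$. In particular $A_d=e^{o(d)}$.

An RM code of minimum distance $d$ has no weights strictly between $d$ and $3d/2$ [19, Chapter 15]. So the dual words with $d<|u|\le w$ contribute at most
$$\sum_{3d/2\le t\le w}\mathcal N(t)\sigma^t\le\sigma^{3d/2}e^{o(d)}=o(\sigma^d).\qquad∎$$

The next lemma is a known heat-smoothing estimate for tail spaces; see Mendel and Naor [20]. We include the standard argument by complex interpolation. From here on, norms and expectations are with respect to $U_n$.

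**Lemma 12.** For $1<q<\infty$ and $0<\eta<1$, there is $\zeta=\zeta(q,\eta)<1$ with the following property. If $g$ lies in the span of $\{\chi_u:|u|>w\}$, then $\|T_\eta g\|_q\le\zeta^w\|g\|_q$.

*Proof.* The operator $T_z$ is a contraction on $L^1$ and $L^\infty$ for $z\in[-1,1]$. It is a contraction on $L^2$ for complex $|z|\le1$. The function $\tanh$ maps the strip $|\operatorname{Im}s|\le\pi/4$ into the closed unit disc.

For real $x,y$ with $|y|\le\pi/4$, apply Stein's interpolation theorem to the family $s\mapsto T_{\tanh(x+iys)}$ on $0\le\operatorname{Re}s\le1$. It shows that $T_{\tanh(x+i\vartheta y)}$ is a contraction on $L^q$, where $\vartheta=2\min(1/q,\,1-1/q)$.

Thus $z\mapsto T_{\tanh(\vartheta\operatorname{artanh}z)}\,g$ is holomorphic in the unit disc and has $L^q$ norm at most $\|g\|_q$. It vanishes at $0$ to order greater than $w$. By the Schwarz lemma, its norm at $z$ is at most $|z|^w\|g\|_q$. Take $z=\zeta=\tanh(\vartheta^{-1}\operatorname{artanh}\eta)$. ∎

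## 6. Proof of Theorem 1

First let $\alpha<\infty$. If $\alpha>1$, put $q=\alpha$. If $\alpha\le1$, choose $q>1$ close enough to $1$ that $c_q(\rho)<R\ln2$. In both cases there is $\rho'\in(\rho,1)$ with $c_q(\rho')<R\ln2$. Define $\tau$ by $c(\tau)=c_q(\rho')$.

Theorem 2, Proposition 10 and (9) give
$$0\le\ln\|f_{\rho'}\|_q\le\Delta_q(C,\rho')\le\Delta_1(C,\tau)=o(w). \tag{10}$$

For $\sigma\in\{\rho,\rho'\}$, split (1) as $f_\sigma=1+p_\sigma+g_\sigma$. Here $p_\sigma$ contains the terms with $0<|u|\le w$, and $g_\sigma$ contains those with $|u|>w$. Lemma 11 gives
$$\|p_\sigma\|_\infty=o(1),\qquad\mathbb Ep_\rho^2=(1+o(1))A_d\rho^{2d}. \tag{11}$$
By (10) and (11), $\|g_{\rho'}\|_q\le e^{o(w)}$. Since $g_\rho=T_{\rho/\rho'}g_{\rho'}$, Lemma 12 gives
$$\|g_\rho\|_q\le e^{-\Omega(w)}. \tag{12}$$

Define
$$\Phi(t)=\frac{t^\alpha-1-\alpha(t-1)}{\alpha-1},$$
interpreted as $t\ln t-t+1$ when $\alpha=1$. Near $x=0$ we have $\Phi(1+x)=\frac\alpha2x^2(1+O(|x|))$. Also, $\Phi$ is Lipschitz on $[1/4,7/4]$, and $\Phi(t)=O(1+t^q)$ on $[0,\infty)$. Therefore
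$$|\Phi(t)-\Phi(s)|=O\big(|t-s|+|t-s|^q\big)\qquad\text{for }t\ge0,\ \tfrac12\le s\le\tfrac32 .$$
Apply this with $t=f_\rho$ and $s=1+p_\rho$. By (11), (12) and $d=o(w)$,
$$\mathbb E\Phi(f_\rho)=\mathbb E\Phi(1+p_\rho)+O(e^{-\Omega(w)})=(1+o(1))\,\frac\alpha2A_d\rho^{2d}.$$
This tends to zero because $A_d=e^{o(d)}$. For $\alpha=1$ it equals $\Delta_1$. For $\alpha\ne1$,
$$\Delta_\alpha=\frac{\ln\big(1+(\alpha-1)\mathbb E\Phi(f_\rho)\big)}{\alpha-1}=(1+o(1))\,\mathbb E\Phi(f_\rho).$$

Finally, let $\alpha=\infty$. By (1), $f_\rho$ is largest at $0$, so
$$\Delta_\infty(C,\rho)=\ln\sum_{u\in C^\perp}\rho^{|u|}=\Delta_2(C,\sqrt\rho).$$
Since $c_\infty(\rho)=\ln(1+\rho)=c_2(\sqrt\rho)$, the case $\alpha=2$ applies. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 3.* Abbe and Sandon [10] (see also [12]) proved that RM codes whose rates stay a fixed amount below the capacity of a BMS channel have vanishing block error under maximum-likelihood decoding. With ties broken uniformly, this error probability is the same for every codeword. This gives reliability.

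For secrecy we use the reduction of [1]. Let $\mathsf m$ be the message, $Y_e$ the output of $W_e$, and $Q$ the output law of $W_e$ for a uniform bit. By channel symmetry, $D(P_{Y_e|\mathsf m}\|Q^{\otimes n})=\Delta(C_e,W_e)$ for every message. Choose $\tau$ with $c(\tau)=I_e\ln2$. For every message distribution, Lemma 5 gives
$$I(\mathsf m;Y_e)\le\mathbb ED(P_{Y_e|\mathsf m}\|Q^{\otimes n})=\Delta(C_e,W_e)\le\Delta_1(C_e,\tau).$$
By Theorem 1, the right side is $\exp(-n^{1/2+o(1)})$. ∎

*Proof of Corollary 4.* This is an instance of channel duality [22], which we verify directly. Write the code as $C^\perp$. Then $C$ is an RM code with limiting rate in $(1-h(\delta),1)$.

The Gram matrix of the codeword states is $\Gamma_{uv}=\rho^{|u+v|}$ for $u,v\in C^\perp$. The characters of $C^\perp$ diagonalize it. By (1), its eigenvalues are $f_\rho(y)$ for $y\in\mathbb F_2^n/C$. The square-root measurement identifies $u$ correctly with probability
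$$\big((\sqrt\Gamma)_{uu}\big)^2=\big(\mathbb E\sqrt{f_\rho}\big)^2=e^{-\Delta_{1/2}(C,\rho)}.$$
Apply Theorem 1 with $\alpha=1/2$. ∎
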